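\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
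\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{im}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Universality of randomly rotated matrices]{Universality of randomly rotated matrices:\\ local statistics for non-commutative polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider selfadjoint matrices with prescribed spectra, conjugated by independent Haar unitary or Haar orthogonal matrices. We show that every selfadjoint non-commutative polynomial in those matrices which involves at least two of them and is not composite (and has real coefficients in the orthogonal case) has Wigner--Dyson statistics: at every fixed bulk energy outside of an explicit finite set, the rescaled eigenvalues converge to the sine process. The limiting marginal distributions may have atoms or be singular, and no rate of convergence is required. We only ask that their supports contain more points than an explicit number determined by the polynomial. On the way we prove that the polynomial in the corresponding free variables has, outside of the same finite set, a continuous density which is real analytic wherever it is positive. The main new tool is a dimension inequality for approximate eigenvectors of free variables, in which the marginals enter only through their atoms.
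\end{abstract}

\maketitle

\section{Introduction}

What does the spectrum of a selfadjoint polynomial $P$ in several large matrices look like, if we prescribe the spectrum of each matrix and rotate their eigenspaces at random? On the global scale the answer is given by Voiculescu's asymptotic freeness \cite{Voi91}: the eigenvalue distribution converges to the distribution $\mu$ of $P(X_1,\dots,X_d)$, where the $X_j$ are free and have the prescribed distributions.

Arizmendi, C\'ebron, Speicher and Yin \cite{ACSY} determined the atoms of $\mu$. They are exactly the unavoidable ones, which occur for every relative position of the eigenspaces. So a random rotation removes all macroscopic degeneracies that can be removed. One expects much more. The rest of $\mu$ should have a smooth density, a question which is left open in \cite{ACSY}, and the individual eigenvalues should repel each other in the same way as those of a Gaussian matrix. We will prove both statements.

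For the sum of two variables they are known. The regularity of the free additive convolution is due to Belinschi \cite{Bel08}, the local law on the optimal scale to Bao, Erd\H{o}s and Schnelli \cite{BES17}, and the universality of the local statistics to Che and Landon \cite{CL19}.

For general polynomials, precise results have required special marginals. For semicircular variables the Cauchy transform of $\mu$ is algebraic \cite{SS15}, and under finite free Fisher information the distribution function is H\"older continuous \cite{BM20}. Figalli and Guionnet \cite{FG16} proved universality for polynomials in Gaussian matrices which are small perturbations of one variable. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN20} proved local laws for polynomials in Wigner matrices under conditions on the associated Dyson equation. Very recently, Guionnet, Huang and Wang \cite{GHW26} established bulk universality, at all but finitely many energies, for all noncomposite polynomials in Wigner matrices. In these three works the limiting marginals are semicircular. Here they will be essentially arbitrary.

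\subsection{Main results}
Let $\A=\C\langle x_1,\dots,x_d\rangle$, with selfadjoint indeterminates. A polynomial is \emph{composite} if it equals $f(Q)$, with $Q\in\A$ and $f$ a polynomial in one variable of degree at least two. It is \emph{reducible} if it is a product of two non-constant elements of $\A$. The derivative $\partial_j:\A\to\A\otimes\A$ is given on words by $\partial_jw=\sum_{w=w'x_jw''}w'\otimes w''$. We denote by $r_j$ the rank of the tensor $\partial_jP$; it is at most the number of occurrences of $x_j$ in $P$.

The following assumptions are in force throughout.
\begin{itemize}
\item We have $d\geq2$, and $P\in\A$ is selfadjoint, not composite, and contains each of the variables.
\item For each $j$, $\mu_j$ is a compactly supported probability measure on $\R$ whose support has more than $2r_j$ points (for example, infinitely many).
\end{itemize}
Let $\alpha_j<1$ be the largest mass which $\mu_j$ gives to a set of $r_j$ points. We put $\cS=\cS_1\cup\cS_2$, where
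\begin{align*}
\cS_1&=\{E\in\R: P-E\text{ is reducible}\},\\
\cS_2&=\Big\{E\in\R:(\mu_1\otimes\dots\otimes\mu_d)\{t\in\R^d:P(t)=E\}\geq\prod_j(1-\alpha_j)\Big\}.
\end{align*}
If none of the $\mu_j$ has an atom, we simply put $\cS=\cS_1$. The set $\cS_2$ is clearly finite. So is $\cS_1$, by Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vol20}, which says that $P$ is composite as soon as $P-E$ is reducible for infinitely many $E$.

In our main theorem, $\rho$ is the continuous density of $\mu$ on $\R\setminus\cS$, whose existence is part of Theorem \ref{thm:density}. The processes $\mathrm{Sine}_1$ and $\mathrm{Sine}_2$ are the bulk limits of the GOE and the GUE.

\begin{theorem}\label{thm:main}
Let $A_1^N,\dots,A_d^N$ be deterministic real diagonal $N\times N$ matrices with uniformly bounded norms, whose eigenvalue distributions $\mu_j^N$ converge weakly to $\mu_j$. Let $U_1,\dots,U_d$ be independent and Haar distributed on the unitary group $(\beta=2)$ or on the orthogonal group $(\beta=1)$. If $\beta=1$, assume that $P$ has real coefficients. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of
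$$P(U_1A_1^NU_1^*,\dots,U_dA_d^NU_d^*).$$
Then, for every $E\in\R\setminus\cS$ with $\rho(E)>0$, the point process
$$\sum_{i=1}^N\delta_{N\rho(E)(\lambda_i-E)}$$
converges in distribution, for the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity one.
\end{theorem}

By conditioning on the spectra, the same holds for any independent unitarily (or orthogonally) invariant ensembles whose eigenvalue distributions converge in probability to the $\mu_j$, and whose norms are bounded by a constant with probability tending to one. This includes Gaussian and Wishart matrices, and mixtures of them with deterministic spectra.

The regularity of $\mu$ is a main step in the proof, and we state it separately.

\begin{theorem}\label{thm:density}
Let $X_1,\dots,X_d$ be free selfadjoint variables with distributions $\mu_1,\dots,\mu_d$, and let $\mu$ be the distribution of $P(X_1,\dots,X_d)$. On $\R\setminus\cS$, the measure $\mu$ is absolutely continuous with a continuous density $\rho$, and $\rho$ is real analytic wherever it is positive.
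\end{theorem}

The eigenvalues of a composite polynomial $f(Q)$ are the images of those of $Q$, so that distant parts of the spectrum of $Q$ get superposed. This is why we consider noncomposite polynomials, as in \cite{GHW26}. Some lower bound on the size of the supports is also necessary, see Section \ref{sect:examples}. We make no claim about the local statistics at the points of $\cS$ or at the spectral edges.

\subsection{How to deal with arbitrary marginals}
Our general route is the one which is used for Wigner matrices in \cite{GHW26}. One linearizes $P$, proves that the resulting matrix equations are stable, deduces that the eigenvectors near $E$ equidistribute, and arrives at the loop equations which, by a theorem of Bourgade and Huang \cite{BH26}, characterize the sine process.

The difficulty lies in the stability. For semicircular variables the self-energy is an explicit linear function of the matrix-valued Cauchy transform. For general marginals we only have the subordination equations. These contain integrals $\int(a_jt-\omega_j)^{-1}d\mu_j(t)$ against measures with no regularity, and the matrices $\omega_j$ could blow up, or produce a pole on the support of $\mu_j$, as we approach the real axis.

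We show that such a degeneration forces the approximate eigenvectors of $P(X)$ to satisfy more linear relations than those contained in the eigenvalue equation. Theorem \ref{thm:dimension} bounds the number of such relations in terms of the atoms of the marginals alone. In the simplest case it says that two free variables can have a common approximate eigenvector, with eigenvalues $t_1$ and $t_2$, only if $\mu_1(\{t_1\})+\mu_2(\{t_2\})\geq1$. We then compare the free situation with commuting scalars, in the spirit of \cite{ACSY}. This shows that an additional relation can only occur at a large atom of the classical distribution of $P$, which explains the set $\cS_2$. Outside of $\cS$, irreducibility then gives all the stability we need.

The probabilistic part turns out to be short. We never prove a local law on the optimal scale. The Poincar\'e inequality on the compact groups takes us slightly below the scale $N^{-1/2}$, and from there we can pass directly to the loop equations on the scale $1/N$.

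\subsection{Organization of the article}
Section \ref{sect:prelim} collects the necessary facts on linearizations, subordination, Haar matrices and loop equations. Section \ref{sect:eigenvectors} treats approximate eigenvectors of free variables. In Section \ref{sect:density} we prove the stability of the subordination equations and Theorem \ref{thm:density}. Section \ref{sect:meso} contains the estimates for random matrices on mesoscopic scales, and Section \ref{sect:micro} the proof of Theorem \ref{thm:main}. Examples are given in Section \ref{sect:examples}.

\section{Preliminaries}\label{sect:prelim}

We write $\Im a=(a-a^*)/2i$. For a tuple $\kappa=(\kappa_1,\dots,\kappa_d)$ we put $\kappa_{\neq j}=\sum_{i\neq j}\kappa_i$. The trace $\Tr$ and the Hilbert--Schmidt norm $\|\cdot\|_\HS$ are not normalized, and $\tr=N^{-1}\Tr$ on $M_N(\C)$.

\subsection{Linearization}
Minimal selfadjoint linearizations are well known, see for instance \cite{EKN20}. We give a construction which exhibits the properties that we will use.

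For a word $w$, let $w^{-1}P$ be obtained by keeping the monomials of $P$ which begin with $w$ and deleting this prefix. Let $\U$ be the span of the $w^{-1}P$ for non-empty $w$. This is the smallest subspace with $\partial_jP\in\A\otimes\U$ for all $j$. It contains $1$, it satisfies $\partial_j\U\subset\A\otimes\U$, and its elements have degree less than $\deg P$. Choose a basis $u_1=1,u_2,\dots,u_n$ of $\U$ in which $u_2,\dots,u_n$ have no constant term, and let $u$ be the column with these entries. If $P$ has real coefficients we choose the $u_k$ with real coefficients.

The tensor $\partial_jP$ is fixed by the involution $(p\otimes q)^\dagger=q^*\otimes p^*$. Hence
\begin{equation}\label{eq:aj}
\partial_jP=\sum_{k,l}(a_j)_{kl}\,u_k^*\otimes u_l
\end{equation}
with selfadjoint $a_j\in M_n(\C)$ of rank $r_j\geq1$. The minimality of $\U$ means that
\begin{equation}\label{eq:minimal}
\ker a_1\cap\dots\cap\ker a_d=\{0\}.
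\end{equation}
Let $e_1,\dots,e_n$ be the canonical basis of $\C^n$ and put $J=e_1e_1^*$.

\begin{lemma}\label{lem:lin}
There is a selfadjoint $a_0\in M_n(\C)$ such that $L=a_0+\sum_ja_jx_j$ satisfies $Lu=e_1P$. The matrix $L'$ obtained from $L$ by deleting the first row and column is invertible over $\A$.
\end{lemma}

\begin{proof}
A telescoping sum for each monomial of $P$ gives
$$1\otimes P-\sum_{j,k,l}(a_j)_{kl}u_k^*\otimes x_ju_l=P\otimes1-\sum_{j,k,l}(a_j)_{kl}u_k^*x_j\otimes u_l.$$
This tensor is fixed by $\dagger$ and lies in $(\U^*\otimes\A)\cap(\A\otimes\U)$. So it equals $\sum(a_0)_{kl}u_k^*\otimes u_l$ with $a_0$ selfadjoint. Comparing the coefficients of $u_k^*$ gives $Lu=e_1P$.

Write $u=e_1+\sum_jx_jD_ju$ with $D_j\in M_n(\C)$. The $D_j$ have zero first row and are jointly nilpotent. Let $\pi$ delete the first row. From $\pi Lu=0$ we get $\pi a_0e_1=0$ and $\pi a_j=-\pi a_0D_j$. Hence $L'=a_0'(1-\sum_jD_j'x_j)$, and the second factor is invertible. If $c^*a_0'=0$, then $c^*\pi a_j=0$ for all $j$, and $c=0$ by \eqref{eq:minimal}.
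\end{proof}

The unipotent matrix $T$ with columns $u,e_2,\dots,e_n$ thus satisfies
\begin{equation}\label{eq:schur}
T^*(L-zJ)T=(P-z)\oplus L'\qquad(z\in\C).
\end{equation}

Given $E\in\R$, we call a pair $(Z',Z)$ of subspaces of $\C^n$ \emph{invariant} if each of the matrices $a_0-EJ,a_1,\dots,a_d$ maps $Z'$ into $Z$. We need the following fact from the factorization theory of free algebras \cite[Section 3.2]{Coh06}. Let $f\in\A$ be irreducible, and let $M$ be obtained from $f\oplus 1_{n-1}$ by multiplying on both sides with invertible matrices over $\A$. Then in every factorization of $M$ into two square matrices over $\A$, one factor is invertible.

\begin{lemma}\label{lem:irred}
Let $E\in\R\setminus\cS_1$.
\begin{enumerate}
\item If $(Z',Z)$ is invariant, $Z'\neq\{0\}$ and $\dim Z'\geq\dim Z$, then $Z'=Z=\C^n$.
\item If $aT'=Ta$ for all $a\in\{a_0-EJ,a_1,\dots,a_d\}$, where $T,T'\in M_n(\C)$, then $T=T'$ is a scalar.
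\item If, for some $j$ and $t$, we have $(a_0-EJ+ta_j)v=0$ and $a_iv=0$ for all $1\leq i\leq d$ with $i\neq j$, then $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:minimal} we have $Z\neq\{0\}$. Suppose that $Z\neq\C^n$, and shrink $Z'$ so that $\dim Z'=\dim Z$. In suitable bases $L-EJ$ is block triangular with two square diagonal blocks. By \eqref{eq:schur} and the fact above, one of them is invertible over $\A$. Passing to the invariant pair $(Z^\perp,Z'^\perp)$ exchanges the two blocks up to adjoints, so we may assume that the block from $Z'$ to $Z$ is invertible. Then each $y\in Z$ equals $(L-EJ)\xi$ with $\xi\in\A^n$, and $u^*y=(P-E)\xi_1$. Comparing degrees gives $u^*y=0$, so $y=0$. This is a contradiction.

(2) Let $\alpha$ be an eigenvalue of $T'$. The images of $T'-\alpha$ and $T-\alpha$ form an invariant pair, so by (1) the rank of $T'-\alpha$ is at most that of $T-\alpha$. Now apply (1) to the pair of their kernels.

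(3) If $v\neq0$, then (1), applied to $(\C v,\C a_jv)$, gives $n=1$. Then $a_i=0$ for $i\neq j$, which is excluded.
\end{proof}

\subsection{Subordination}
Let $X_1,\dots,X_d$ be free with distributions $\mu_j$ in a tracial $W^*$-probability space $(\mathcal M,\tau)$. We use the same letter for a polynomial and for its evaluation. For $\eta=\Im z>0$ put
$$G=(P-z)^{-1},\qquad m=\tau(G),\qquad \bG=(L-zJ)^{-1}.$$
By \eqref{eq:schur} we have, for these as for any selfadjoint variables,
\begin{equation}\label{eq:bigG}
\bG=uGu^*+0\oplus L'^{-1},\qquad \Im\bG=u(\Im G)u^*=\eta\,\bG J\bG^*.
\end{equation}
The matrices $g=(\id\otimes\tau)(\bG)$ and $g_j=(\id\otimes\tau)(\bG X_j)$ satisfy $g_{11}=m$ and
\begin{equation}\label{eq:sumrule}
(a_0-zJ)g+\sum_ja_jg_j=1=g(a_0-zJ)+\sum_jg_ja_j.
\end{equation}
Whenever $g$ is invertible we put $F=-g^{-1}$, $\sigma_j=Fg_ja_j$ and $\omega_j=F-\sigma_j$. Then \eqref{eq:sumrule} gives
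\begin{equation}\label{eq:omega}
F=zJ-a_0+\sum_j\sigma_j,\qquad\omega_j=zJ-a_0+\sigma_{\neq j}.
\end{equation}

\begin{lemma}\label{lem:subord}
Suppose that $g(z)$ is invertible. Then $\Im\omega_j\geq0$, the inverse $R_j(t)=(a_jt-\omega_j)^{-1}$ exists for $t\in\supp\mu_j$, and
\begin{equation}\label{eq:subord}
(\id\otimes\tau)(\bG f(X_j))=\int fR_j\,d\mu_j
\end{equation}
for bounded Borel functions $f$. The functions $\gamma_j=1+R_jF$ and $\tilde\gamma_j=1+FR_j$ have $\mu_j$-mean zero, $\gamma_j(t)$ and $\tilde\gamma_j(t)^*$ vanish on $\ker a_j$, and
\begin{equation}\label{eq:imag}
\Im\sigma_j=\int\gamma_j^*(\Im\omega_j)\gamma_j\,d\mu_j=\int\tilde\gamma_j(\Im\omega_j)\tilde\gamma_j^*\,d\mu_j.
\end{equation}
\end{lemma}

\begin{proof}
The $a_j\otimes X_j$ are free over $M_n(\C)$. Voiculescu's subordination theorem \cite{Voi00} says that, for $\Im b>0$, the conditional expectation of $(L-b)^{-1}$ onto $M_n(W^*(X_j))$ is $(a_jX_j-\omega)^{-1}$ for some $\omega\in M_n(\C)$ with $\Im\omega>0$. Multiplying on the right by $a_jX_j-\omega$ and applying $\id\otimes\tau$ shows that $\omega$ is given by our formula for $\omega_j$. Take $b=zJ+i\varepsilon$ and let $\varepsilon\to0$ to get the first assertions.

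Integrating $(a_jt-\omega_j)R_j(t)=1$ gives also $\sigma_j=a_jg_jF$. Since $\gamma_j=R_j(a_jt+\sigma_j)$ and $\tilde\gamma_j=(a_jt+\sigma_j)R_j$, the assertion on $\ker a_j$ follows. Finally, $\Im R_j=R_j^*(\Im\omega_j)R_j$ and $\Im F=F^*(\Im g)F$. Hence
$$\Im F=\int(\gamma_j-1)^*(\Im\omega_j)(\gamma_j-1)\,d\mu_j=\int\gamma_j^*(\Im\omega_j)\gamma_j\,d\mu_j+\Im\omega_j.$$
The second formula in \eqref{eq:imag} is obtained with the adjoints on the other side.
\end{proof}

\subsection{Haar matrices}
Let $X_j^N=U_jA_j^NU_j^*$ be as in Theorem \ref{thm:main}. For each $p\in\A$ we have $\tr p(X^N)\to\tau(p)$ in probability \cite{Voi91,CS06}.

For $K\in M_N(\C)$, antisymmetric if $\beta=1$, let $\nabla_K^j$ be the complexified invariant vector field with $\nabla^j_KU_j=KU_j$. It satisfies $\nabla_K^jf(X_j^N)=[K,f(X_j^N)]$ for every function $f$. We will use the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
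\Var\Phi\leq\frac CN\sum_j\E\sup_{\|K\|_\HS\leq1}|\nabla_K^j\Phi|^2
\end{equation}
for smooth functions $\Phi$ of $X^N$, see \cite[Chapter 5]{Mec19}. (The law of $X^N$ does not change if we use $SU(N)$ or $SO(N)$.)

Put $\theta=2/\beta-1\in\{0,1\}$. Let $B$ be a smooth $M_N(\C)$-valued function with $\nabla_K^jB=\sum_lB_l'KB_l''$. Then
\begin{equation}\label{eq:ibp}
\E\Big[\Phi\sum_l\Big(\tr B_l'\,\tr B_l''-\frac\theta N\tr\big(B_l'(B_l'')^T\big)\Big)\Big]+\frac1{N^2}\E\big[\nabla^j_{B-\theta B^T}\Phi\big]=0.
\end{equation}
Indeed, $\E\nabla^j_K(\Phi B_{ab})=0$ for $K=e_ae_b^*-\theta e_be_a^*$ by the invariance of the Haar measure, and we sum over $1\leq a,b\leq N$. We refer to the terms with the factor $\theta/N$ as the \emph{transposed terms}.

\subsection{Loop equations}
We will use the following special case of the convergence criterion of Bourgade and Huang.

\begin{theorem}[{\cite[Theorem 1.9]{BH26}}]\label{thm:BH}
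Let $s_N(w)=c_N+\sum_{i=1}^N(y_i^N-w)^{-1}$, with $c_N\in\R$ and random $y_i^N\in\R$. Suppose that for each $k\geq1$, uniformly for $w_1,\dots,w_k$ in compact subsets of $\C\setminus\R$,
\begin{multline*}
\E\Big[\big(\theta s_N'(w_1)+s_N(w_1)^2+1\big)\prod_{a=2}^ks_N(w_a)\Big]\\
+\frac2\beta\,\E\Big[\sum_{a=2}^k\partial_{w_a}\frac{s_N(w_1)-s_N(w_a)}{w_1-w_a}\prod_{b\neq1,a}s_N(w_b)\Big]\\
=o(1)\Big(1+\E\max_a|s_N(w_a)|^{k+1}\Big).
\end{multline*}
Then $\sum_i\delta_{y_i^N}$ converges in distribution, for the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
\end{theorem}

\section{Approximate eigenvectors of free variables}\label{sect:eigenvectors}

\subsection{A dimension inequality}
Approximate eigenvectors are conveniently described by limits of vector states.

\begin{definition}
A state $\varphi$ on $\A$ is \emph{tempered} if it is a pointwise limit of states $p\mapsto\tau(q^*pq)$, with $q\in\A$ and $\tau(q^*q)=1$. We denote by $\cH_\varphi$ the left $\A$-module $\A/\{p:\varphi(p^*p)=0\}$, with the inner product $\langle p,q\rangle=\varphi(q^*p)$, and by $\Omega$ the class of $1$.
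\end{definition}

The tempered states form a compact metrizable set. The next theorem holds for all compactly supported marginals. Its proof is a first moment count in a random matrix model; counts of this kind for random representations of free groups appear in Austin's work \cite{Aus25}.

\begin{theorem}\label{thm:dimension}
Let $\varphi$ be tempered, let $\K_1,\dots,\K_d$ be finite-dimensional subspaces of $\cH_\varphi$, and put $\nu_j(t)=\dim\{\zeta\in\K_j:x_j\zeta=t\zeta\}$. Then
$$\dim\sum_j(\K_j+x_j\K_j)\geq\sum_j\Big(\dim\K_j-\int\nu_j\,d\mu_j\Big).$$
\end{theorem}

\begin{proof}
Put $\K_j^+=\K_j+x_j\K_j$ and $\K^+=\sum_j\K_j^+$. Let $k_j$, $l_j$ and $l$ be the dimensions of $\K_j$, $\K_j^+$ and $\K^+$. We use a unitary matrix model $X^N$ as in Theorem \ref{thm:main}. For $0<\varepsilon<1$, let $\mathcal E_{N,\varepsilon}$ be the event that there is an isometry $S:\K^+\to\C^N$ with
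$$\|(X_j^NS-Sx_j)|_{\K_j}\|\leq\varepsilon\qquad(1\leq j\leq d).$$

First we show that the probability of $\mathcal E_{N,\varepsilon}$ tends to one. Choose a linear lifting $\zeta\mapsto p_\zeta$ from $\K^+$ to $\A$. For $q\in\A$ and an independent uniform unit vector $\xi\in\C^N$, put $\psi=q(X^N)\xi$ and $S_0\zeta=p_\zeta(X^N)\psi$. For each $p\in\A$ we have $\langle p(X^N)\psi,\psi\rangle\to\tau(q^*pq)$ in probability. By the choice of $q$, this limit can be made arbitrarily close to $\varphi(p)$ for finitely many given $p$. Since $x_jp_\zeta-p_{x_j\zeta}$ vanishes in $\cH_\varphi$ for $\zeta\in\K_j$, we can thus make $S_0^*S_0-1$ and $(X_j^NS_0-S_0x_j)|_{\K_j}$ as small as we wish, with probability tending to one. Then $S=S_0(S_0^*S_0)^{-1/2}$ is as required.

Next we bound this probability from above. On $\mathcal E_{N,\varepsilon}$, the isometry $T_j=U_j^*S|_{\K_j^+}$ satisfies $\|\Lambda_jT_j\|_\HS\leq\sqrt{k_j}\,\varepsilon$, where $\Lambda_j$ is the deterministic linear map
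$$\Lambda_jT=(A_j^NT-Tx_j)|_{\K_j}.$$
This map acts separately on the $N$ rows of $T$. On a row belonging to the diagonal entry $t$ of $A_j^N$, it acts by composition with $t-x_j:\K_j\to\K_j^+$, so its kernel there has dimension $l_j-k_j+\nu_j(t)$.

Let $\mathcal L_j$ be the spectral subspace of $\Lambda_j^*\Lambda_j$ for $[0,\delta^2]$. Its dimension is $N\int n_{j,\delta}\,d\mu_j^N$, where $n_{j,\delta}$ is upper semicontinuous and decreases to $l_j-k_j+\nu_j$ as $\delta\downarrow0$. Given $\vartheta>0$, we can therefore fix $\delta>0$ such that, for large $N$,
$$\dim\mathcal L_j\leq N\Big(l_j-k_j+\int\nu_j\,d\mu_j+\vartheta\Big).$$
The constants $C$ below may depend on $\delta$, but not on $\varepsilon$ or $N$. The map $T_j$ lies within $C\varepsilon$ of the ball of radius $\sqrt{l_j}$ in $\mathcal L_j$, and this ball has an $\varepsilon$-net with at most $(C/\varepsilon)^{2\dim\mathcal L_j}$ elements. The isometries $\K^+\to\C^N$ have an $\varepsilon$-net consisting of at most $(C/\varepsilon)^{2Nl}$ isometries. So on $\mathcal E_{N,\varepsilon}$ there are net points $S'$ and $T_j'$ with
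$$\big\|U_j^*S'|_{\K_j^+}-T_j'\big\|\leq C\varepsilon\qquad(1\leq j\leq d).$$

For fixed net points these $d$ events are independent. Reveal the $l_j$ columns of $U_j^*S'|_{\K_j^+}$ one after the other. Each is conditionally uniform on a unit sphere of real dimension at least $2(N-l_j)$. Hence the $j$-th event has probability at most $(C\varepsilon)^{2l_j(N-l_j)}$. Altogether
$$\mathbb P(\mathcal E_{N,\varepsilon})\leq C^N\varepsilon^{2N(D-d\vartheta)-C},\qquad D=\sum_j\Big(k_j-\int\nu_j\,d\mu_j\Big)-l.$$
If $D>0$, we choose $\vartheta<D/d$ and then $\varepsilon$ so small that this bound tends to zero. This contradicts the first part.
\end{proof}

\subsection{Comparison with commuting variables}
For $y\in\C^n$ we write $\zeta_y=(y^*u)\Omega\in\cH_\varphi$.

\begin{prop}\label{prop:generic}
Let $E\in\R\setminus\cS$, and let $\varphi$ be a tempered state with $\varphi((P-E)^2)=0$. Then $y\mapsto\zeta_y$ is injective, and for each $j$ the space $\K_j=\{\zeta_y:y\in\im a_j\}$ contains no eigenvector of $x_j$.
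\end{prop}

\begin{proof}
Let $\K=\U\Omega$, and let $\cR$ be the space of relations
$$\cR=\Big\{(\zeta^0,\dots,\zeta^d)\in\K\oplus\K_1\oplus\dots\oplus\K_d:\zeta^0+\sum_jx_j\zeta^j=0\Big\}.$$
By Theorem \ref{thm:dimension}, the function
$$f(t)=\dim\cR-\dim\K-\sum_j\nu_j(t_j)\qquad(t\in\R^d)$$
has non-positive mean under $\mu_1\otimes\dots\otimes\mu_d$. We claim that $\dim\cR\leq\dim\K$. If no marginal has an atom, this is immediate.

In general, note that $(L-EJ)u\Omega=0$. So we have a conjugate-linear map
$$\iota:\C^n\to\cR,\qquad\iota(v)=(\zeta_{(a_0-EJ)v},\zeta_{a_1v},\dots,\zeta_{a_dv}).$$
For $t\in\R^d$, consider the map $\cR\to\K$ which sends a relation to $\zeta^0+\sum_jt_j\zeta^j$. Its kernel has dimension at least $\sum_j\nu_j(t_j)$, since it contains $(-\sum_jt_j\zeta^j,\zeta^1,\dots,\zeta^d)$ whenever $x_j\zeta^j=t_j\zeta^j$ for all $j$. It sends $\iota(v)$ to $\zeta_{(L(t)-EJ)v}$. By \eqref{eq:schur} it is therefore onto if $P(t)\neq E$, and has corank at most one otherwise. Hence $f(t)\geq-1_{\{P(t)=E\}}$.

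Suppose that $\dim\cR>\dim\K$. Then $f\geq1$ on the set where all $\nu_j(t_j)$ vanish. Since $\dim\K_j\leq r_j$, this set has measure at least $\prod_j(1-\alpha_j)$. As $E\notin\cS_2$, the mean of $f$ is then positive. This contradiction proves the claim.

Now put $Z=\{y:\zeta_y=0\}$ and $Z'=\ker\iota$. This pair is invariant, and
$$\dim Z'\geq n-\dim\cR\geq n-\dim\K=\dim Z.$$
Since $e_1\notin Z$, Lemma \ref{lem:irred}(1) gives $Z'=\{0\}$. Thus $Z=\{0\}$ and $\iota$ is bijective. A relation $x_j\zeta-t\zeta=0$ with $\zeta\in\K_j$ is therefore of the form $\iota(v)$, with $v$ as in Lemma \ref{lem:irred}(3). Hence $\zeta=0$.
\end{proof}

\section{Densities of polynomials in free variables}\label{sect:density}

In the first two subsections we fix $E\in\R\setminus\cS$ and a sequence $z_k\to E$ in the upper half-plane with
\begin{equation}\label{eq:bulk}
\inf_k\Im m(z_k)>0.
\end{equation}

\subsection{A priori bounds}
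The states $\varphi_z(p)=\tau(p\Im G(z))/\Im m(z)$ are tempered, because $(\Im G(z))^{1/2}$ is a norm limit of polynomials. They satisfy $\varphi_z(|P-z|^2)=\Im z/\Im m(z)$. So Proposition \ref{prop:generic} applies to each limit point of $\varphi_{z_k}$.

\begin{prop}\label{prop:apriori}
Along a subsequence of $(z_k)$, the matrix $g$ is invertible and $g,F,\sigma_j,\omega_j$ converge. The limits satisfy $\Im g>0$ and $\Im\sigma_j\geq c\,a_j^2$ for some $c>0$, and $a_jt-\omega_j$ is invertible for all $t\in\R$.
\end{prop}

\begin{proof}
We may assume that $\varphi_{z_k}$ converges. By \eqref{eq:bigG},
$$y^*(\id\otimes\tau)\big(f(X_j)^2\Im\bG\big)y=\Im m\cdot\varphi_z(q^*q),\qquad q=f(x_j)\,y^*u,$$
for real polynomials $f$. We first take $f=1$. Proposition \ref{prop:generic} gives, at $z=z_k$ with $k$ large,
$$c\Im m\leq\Im g\leq C\Im m.$$
In particular $g$ is invertible, and $F$ is bounded by \eqref{eq:bulk}.

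Put $W_j=\Im\omega_j$ and take now $f(x_j)=x_j-t'$. By Proposition \ref{prop:generic}, compactness and \eqref{eq:subord}, we have for $k$ large
$$\int(t-t')^2\,|W_j^{1/2}R_j(t)y|^2\,d\mu_j(t)\geq c\Im m\,|y|^2$$
for all $y\in\im a_j$ and $t'\in\supp\mu_j$. We combine this with the identity
\begin{equation}\label{eq:resolvent}
R_j(t)-R_j(t')=(t'-t)R_j(t)a_jR_j(t').
\end{equation}
As $\gamma_j$ has mean zero, \eqref{eq:imag} gives for $v\in\C^n$
\begin{align}
v^*(\Im\sigma_j)v&=\frac12\iint\big|W_j^{1/2}(R_j(t)-R_j(t'))Fv\big|^2d\mu_j(t)\,d\mu_j(t')\notag\\
&\geq\frac c2\Im m\int|a_jR_j(t')Fv|^2\,d\mu_j(t').\label{eq:lower}
\end{align}
On the other hand, $\Im\sigma_j\leq\Im F=F^*(\Im g)F\leq C\Im m\,F^*F$. Hence
$$\int|a_jR_j(t)y|^2\,d\mu_j(t)\leq C|y|^2\qquad(y\in\C^n).$$
So $a_jg$ and $a_jg_j$ are bounded. By \eqref{eq:minimal} $g$ is bounded, and so are $\sigma_j=a_jg_jF$ and $\omega_j$. We pass to a convergent subsequence. Jensen's inequality in \eqref{eq:lower}, together with \eqref{eq:bulk}, gives $\Im\sigma_j\geq c\,a_j^2$.

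Suppose that in the limit $(a_jt-\omega_j)v=0$ with $t$ real. Then $v^*(\Im\omega_j)v=0$, and \eqref{eq:omega} gives $a_iv=0$ for $i\neq j$. Thus $\sigma_iv=0$ for $i\neq j$, and $(a_0-EJ+ta_j)v=0$. By Lemma \ref{lem:irred}(3), $v=0$.
\end{proof}

Consequently $R_j$ converges locally uniformly on $\R$ along this subsequence. The identities \eqref{eq:sumrule}, \eqref{eq:omega}, \eqref{eq:imag} and the properties of $\gamma_j,\tilde\gamma_j$ pass to the limit, with $z=E$, $g=\int R_j\,d\mu_j$ and $g_j=\int tR_j\,d\mu_j$.

\subsection{Stability}
In this subsection all quantities denote those limits. Put $S_j=\Im\sigma_j$, so that $\sum_jS_j=\Im F$ and $S_{\neq j}=\Im\omega_j$. We define two linear maps on $M_n(\C)^d$ by
$$(\B\kappa)_j=\int\gamma_j^*\,\kappa_{\neq j}\,\gamma_j\,d\mu_j,\qquad(\tilde\B\kappa)_j=\int\tilde\gamma_j\,\kappa_{\neq j}\,\gamma_j\,d\mu_j.$$
By \eqref{eq:imag}, the tuple $S$ is fixed by $\B$. As for the matrix Dyson equation \cite{AEK19}, stability comes from an argument of Perron--Frobenius type.

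\begin{prop}\label{prop:stability}
The map $1-\tilde\B$ is invertible, and $\ker(1-\B)=\C S$.
\end{prop}

\begin{proof}
Let $\kappa\neq0$ be fixed by $\B$ or by $\tilde\B$. We treat both cases together by doubling the size of the matrices. For $M\in\{a_j,g,g_j,F,R_j\}$, let $\hat M=M\oplus M$ in the first case and $\hat M=M^*\oplus M$ in the second. Put $\hat\gamma_j=1+\hat R_j\hat F$ and
$$\hat\kappa_j=\begin{pmatrix}S_j&c\kappa_j\\c\kappa_j^*&S_j\end{pmatrix}.$$
For every $c>0$ we have, by \eqref{eq:imag},
\begin{equation}\label{eq:doubled}
\hat\kappa_j=\int\hat\gamma_j^*\,\hat\kappa_{\neq j}\,\hat\gamma_j\,d\mu_j.
\end{equation}
In particular $\hat\kappa_j$ vanishes on $\ker\hat a_j$. Moreover, $S_j$ is positive definite on $\im a_j$. Hence there is a largest $c>0$ for which all $\hat\kappa_j$ are positive semidefinite, and we fix it. Then
\begin{equation}\label{eq:extremal}
\hat\kappa_jv=0\quad\text{and}\quad\hat a_jv\neq0\qquad\text{for some $j$ and some $v\in\C^{2n}$.}
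\end{equation}
Since $\hat R_j=(1-\hat\gamma_j)\hat g$, we have for every $j$
$$\hat V:=\hat g^*\Big(\sum_i\hat\kappa_i\Big)\hat g=\int\hat R_j^*\,\hat\kappa_{\neq j}\,\hat R_j\,d\mu_j.$$
Both diagonal blocks of $\hat V$ are equal to $\Im g>0$. So $Z=\ker\hat V$ has trivial intersection with both summands of $\C^n\oplus\C^n$.

We claim that
\begin{equation}\label{eq:claim}
\hat\kappa_j\hat gy=0\quad\Longrightarrow\quad\hat a_j\hat gy\in Z\ \text{ and }\ \hat a_j\hat g_jy\in Z.
\end{equation}
Indeed, by \eqref{eq:doubled} the hypothesis gives $\hat\kappa_{\neq j}(\hat g-\hat R_j(t))y=0$ on $\supp\mu_j$. After multiplication by $\det\hat R_j(t)^{-1}$, the left-hand side is a polynomial in $t$ of degree at most $\operatorname{rank}\hat a_j=2r_j$. By our assumption on the supports it vanishes identically. Then \eqref{eq:resolvent} and continuity give $\hat\kappa_{\neq j}\hat R_j(t)\hat a_j\hat R_j(t')y=0$ for all real $t,t'$. This means that $\hat a_j\hat R_j(t')y\in Z$, and \eqref{eq:claim} follows by integration in $t'$.

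By \eqref{eq:extremal} and \eqref{eq:claim}, $Z\neq\{0\}$. For $y\in Z$, the hypothesis of \eqref{eq:claim} holds for all $j$. Together with \eqref{eq:sumrule}, this shows that $(\hat gZ,Z)$ is an invariant pair for $(L-EJ)\oplus(L-EJ)$. We project it onto the first summand and apply Lemma \ref{lem:irred}(1). It follows that $Z$ and $\hat gZ$ are the graphs of invertible matrices $T$ and $T'$. Invariance says that these are as in Lemma \ref{lem:irred}(2). Hence
$$\hat gZ=Z=\{(y,\alpha y):y\in\C^n\}\qquad\text{for some }\alpha\neq0.$$

In the second case this forces $g^*=g$, which is impossible. So $1-\tilde\B$ is invertible. In the first case, $\hat VZ=\{0\}$ gives $\Im F+\alpha c\sum_j\kappa_j=0$. Therefore $\kappa\mapsto\sum_j\kappa_j$ maps $\ker(1-\B)$ injectively into $\C\Im F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}
Let $E\in\R\setminus\cS$, and suppose first that there is a sequence as in \eqref{eq:bulk}. Put
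$$H_j(\omega)=-\Big(\int(a_jt-\omega)^{-1}d\mu_j(t)\Big)^{-1}-\omega.$$
By Proposition \ref{prop:apriori}, $H_j$ is analytic near the limit $\omega_j$. Its derivative there is
$$\kappa\mapsto\int FR_j\kappa R_jF\,d\mu_j-\kappa=\int\tilde\gamma_j\kappa\gamma_j\,d\mu_j.$$
So the linearization in $\sigma$ of the system
\begin{equation}\label{eq:system}
\sigma_j-H_j(zJ-a_0+\sigma_{\neq j})=0\qquad(1\leq j\leq d)
\end{equation}
at the limit point is $1-\tilde\B$. By the implicit function theorem, \eqref{eq:system} has a locally unique solution, which is analytic in a disc around $E$.

For large $k$ in our subsequence, this solution agrees with $\sigma(z)$ near $z_k$. By the identity theorem, \eqref{eq:subord} holds in the upper half of the disc with $R_j$ built from this solution. Thus $g,g_j,\sigma_j,\omega_j$ and all the functions \eqref{eq:subord} extend analytically across $E$. In particular $m$ does, and $\Im m(E)>0$.

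If there is no sequence as in \eqref{eq:bulk}, then $\Im m(z)\to0$ as $z\to E$. So $\Im m$ has a finite unrestricted limit at each point of $\R\setminus\cS$, and hence extends continuously to this set. By Stieltjes inversion, $\mu$ has there the continuous density $\rho=\Im m/\pi$. Wherever $\rho$ is positive we are in the first case, and $\rho$ is analytic. \qed

\section{Randomly rotated matrices on mesoscopic scales}\label{sect:meso}

We now fix $E\in\R\setminus\cS$ with $\rho(E)>0$. From here on, polynomials as well as $G$ and $\bG$ are evaluated at the random matrices, which we denote by $X_j$. The symbols $\tau,m,g,g_j,F,\sigma_j,\omega_j,R_j$ keep their meaning for the free variables, and their values at $E$ are the limits from above. We write $\langle\cdot\rangle=\id\otimes\tr$ and $m_N=\tr G$, and we put
$$\eta_1=N^{-0.55},\qquad z_1=E+i\eta_1.$$
Errors in identities between $M_n(\C)$-valued measures are understood in total variation.

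\subsection{One resolvent}
The combination of \eqref{eq:ibp} with a variance bound goes back, for sums, to \cite{PV00}; see also \cite{Kar15}. Define measures $\mathsf g_j$ by $\int f\,d\mathsf g_j=\E\langle\bG f(X_j)\rangle$.

\begin{prop}\label{prop:one}
There is $\eta_0>0$ such that, uniformly for $z=E+i\eta$ with $\eta_1\leq\eta\leq\eta_0$ and for $\|f\|_\infty\leq1$,
$$\mathsf g_j(dt)=R_j(t)\,\mu_j^N(dt)+o(1),\qquad\Var\langle\bG f(X_j)\rangle\leq\frac C{N^2\eta^3}.$$
\end{prop}

\begin{proof}
Put $\bar g=\E\langle\bG\rangle$, $\bar g_j=\E\langle\bG X_j\rangle$ and $D(\eta)=\|\bar g-g\|+\sum_j\|\bar g_j-g_j\|$. We choose $\eta_0$ and $c$ small, and consider first those $\eta$ for which $D(\eta)\leq c$. Then $\E\Im m_N\leq C$, so \eqref{eq:bigG} gives
\begin{equation}\label{eq:norms}
\|\bG\|\leq C/\eta,\qquad\E\|\bG\|_\HS^2\leq CN/\eta.
\end{equation}
The derivatives $\nabla_K^i\langle\bG f(X_j)\rangle$ are bounded by $C(N\eta)^{-1}\|K\|_\HS\|\bG\|_\HS$. Hence \eqref{eq:poincare} gives the variance bound.

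We apply \eqref{eq:ibp} with $\Phi=1$ to the $N\times N$ blocks of $\bG f$, where $f=f(X_j)$. Since $\nabla^j_K\bG=-\bG a_j[K,X_j]\bG$, and the transposed terms are $O(1/N\eta)$ by \eqref{eq:norms}, we get
$$\E\big[\langle\bG\rangle a_j\langle\bG X_jf\rangle-\langle\bG X_j\rangle a_j\langle\bG f\rangle+\langle\bG f\rangle-\langle\bG\rangle\tr f\big]=o(1).$$
The variance bound allows us to factorize the expectations, so
$$(\bar ga_jt-\bar g_ja_j+1)\,\mathsf g_j(dt)=\bar g\,\mu_j^N(dt)+o(1).$$

Define $\bar\sigma_j,\bar\omega_j$ from $\bar g,\bar g_j$ as in Section \ref{sect:prelim}. They satisfy \eqref{eq:omega} exactly, and the bracket above is $\bar g(a_jt-\bar\omega_j)$. By Proposition \ref{prop:apriori} and the smallness of $c$ and $\eta_0$, it is uniformly invertible on an interval containing all the spectra. Hence
$$\mathsf g_j(dt)=(a_jt-\bar\omega_j)^{-1}\mu_j^N(dt)+o(1).$$
Integrating and using $\mu_j^N\to\mu_j$, we see that $\bar\sigma$ solves \eqref{eq:system} up to $o(1)$. Since $1-\tilde\B$ is invertible and $\bar\sigma$ is close to $\sigma(E)$, this implies $\bar\sigma=\sigma(z)+o(1)$. So the assertions hold for this $\eta$, and $D(\eta)=o(1)$.

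We have shown that $D(\eta)\leq c$ implies $D(\eta)=o(1)$, uniformly in $\eta$. The function $D$ is continuous, and $D(\eta_0)\to0$ by asymptotic freeness. Hence $D\leq c$ on $[\eta_1,\eta_0]$ for large $N$.
\end{proof}

Let $\V$ be the span of the polynomials $x_1^ku_l$, and let $\cP$ be the span of $\V^*\V$. For $p\in\cP$ put $m_N^p(z)=\tr(pG(z))$, and let $m^p(z)$ be the same quantity for the free variables. By \eqref{eq:bigG}, these are linear combinations of entries of the matrices considered above and of traces of polynomials. So $m^p$ extends analytically across $E$, and
\begin{equation}\label{eq:mp}
\E|m_N^p(E+i\eta)-m^p(E)|^2\to0\qquad\text{if }\eta_1\leq\eta\to0.
\end{equation}
Let $\varphi$ be a limit point of $\varphi_{E+i\eta}$ as $\eta\downarrow0$, and put $\varrho=\Im m(E)=\pi\rho(E)$. For $p\in\cP$ we have
\begin{equation}\label{eq:jump}
m^p(E+i0)-m^p(E-i0)=2i\varrho\,\varphi(p).
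\end{equation}
It follows from \eqref{eq:mp} that
$$\varphi_N(p):=\frac{\E\tr(p\Im G(z_1))}{\E\tr\Im G(z_1)}\to\varphi(p).$$
We write $p^\circ=p-\varphi_N(p)$.

\subsection{Two resolvents}
The next estimate gains a factor $\eta_1$ from the centering of $p$. For Wigner matrices, bounds of this type are the basis of eigenstate thermalization \cite{CES21}.

\begin{prop}\label{prop:two}
For each $p\in\cP$ we have $\E\|G(z_1)p^\circ G(z_1)\|_\HS^2\leq CN/\eta_1^2$.
\end{prop}

\begin{proof}
All resolvents are taken at $z_1$. By linearity we may assume that $p=u^*(b\otimes x_1^k)u$ with $b\in M_n(\C)$ selfadjoint. Then $p^\circ=u^*\br u$ for the selfadjoint matrix $\br=b\otimes X_1^k-\varphi_N(p)J$. We have to show that
$$\Theta:=\E\tr(\Im G\,p^\circ\Im G\,p^\circ)=\E\Tr\langle\Im\bG\,\br\,\Im\bG\,\br\rangle$$
is bounded.

Let $\bG'$ be $\bG$ or $\bG^*$, and put $\bH=\bG'\br\bG$. Define measures $\mathsf h_j$ by $\int f\,d\mathsf h_j=\E\langle\bH f(X_j)\rangle$, and put $h=\E\langle\bH\rangle$ and $h_j=\E\langle\bH X_j\rangle$. Let $M$ be the largest total variation of the $\mathsf h_j$, over all $j$ and both choices of $\bG'$. Expanding the imaginary parts gives $\Theta\leq CM$. We write $\approx$ for equality up to an error $O(1)+o(1)M$. It suffices to show that $\mathsf h_j\approx0$, since then $M\leq C+o(1)M$.

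\emph{Step 1: fluctuations.} By \eqref{eq:bigG} and \eqref{eq:norms},
$$\E\|\bH\|_\HS^2\leq CN(1+\Theta)/\eta_1^2.$$
Moreover,
\begin{equation}\label{eq:dH}
\nabla_K^j\bH=-\bG'a_j[K,X_j]\bH-\bH a_j[K,X_j]\bG+\bG'(\nabla_K^j\br)\bG.
\end{equation}
So \eqref{eq:poincare} gives $\Var\langle\bH f(X_j)\rangle\leq C(1+\Theta)/(N^2\eta_1^4)$ for $\|f\|_\infty\leq1$.

Apply \eqref{eq:ibp} with $\Phi=1$ to the blocks of $\bH f(X_j)$. The last term of \eqref{eq:dH} contributes $O(1)$, by Proposition \ref{prop:one}. By Cauchy--Schwarz, the transposed terms and the errors made in factorizing the remaining expectations are at most
$$C\sqrt{1+\Theta}\,\Big(\frac1{N\eta_1^{3/2}}+\frac1{N^2\eta_1^{7/2}}\Big)=o(1)\sqrt{1+\Theta}\approx0.$$

\emph{Step 2: a linear system.} In the rest of the proof $g,F,\omega_j,R_j$ are the values at $E$. A prime on them denotes the same matrices if $\bG'=\bG$, and their adjoints if $\bG'=\bG^*$. Step 1 and Proposition \ref{prop:one} give
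$$g'(a_jt-\omega_j')\,\mathsf h_j(dt)\approx\big(h-ha_jtR_j(t)+h_ja_jR_j(t)\big)\mu_j^N(dt).$$
Since $1-a_jtR_j(t)=-\omega_jR_j(t)$, this says that
\begin{equation}\label{eq:hj}
\mathsf h_j(dt)\approx R_j'(t)\,k_j\,R_j(t)\,\mu_j^N(dt),\qquad k_j=F'(h\omega_j-h_ja_j).
\end{equation}
Put $\kappa_j=F'hF-k_j$. We integrate \eqref{eq:hj}. As $\|k_j\|\leq CM$, we may replace $\mu_j^N$ by $\mu_j$, and we obtain
$$\kappa_j\approx\int(1+F'R_j')\,k_j\,\gamma_j\,d\mu_j.$$

The identity $\bH(L-z_1J)=\bG'\br$ gives $\sum_jh_ja_j\approx h(EJ-a_0)$. By \eqref{eq:omega} we have $\sum_j\omega_j=EJ-a_0+(d-1)F$. Hence $\sum_jk_j\approx(d-1)F'hF$, and so
$$\sum_j\kappa_j\approx F'hF,\qquad k_j\approx\kappa_{\neq j}.$$
Therefore $\kappa\approx\tilde\B\kappa$ if $\bG'=\bG$, and $\kappa\approx\B\kappa$ if $\bG'=\bG^*$.

\emph{Step 3: conclusion.} In the first case Proposition \ref{prop:stability} gives $\kappa\approx0$. In the second case it gives $\kappa\approx\lambda S$ for some $\lambda=\lambda_N\in\C$, and then $h\approx\lambda\Im g$. But \eqref{eq:bigG} and the definition of $p^\circ$ show that
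$$\Tr(Jh)=\E\Tr\langle\br\,\bG J\bG^*\rangle=\eta_1^{-1}\,\E\tr(p^\circ\Im G)=0,$$
whereas $\Tr(J\Im g)=\varrho>0$. So $\lambda\approx0$, and again $\kappa\approx0$. In both cases $k_j\approx0$, and \eqref{eq:hj} gives $\mathsf h_j\approx0$.
\end{proof}

\section{Local statistics}\label{sect:micro}

For $w\in\C\setminus\R$ we put
$$z(w)=E+\frac w{N\varrho},\qquad s_N(w)=\frac{m_N(z(w))-\Re m(E)}\varrho.$$
Then $s_N$ is of the form required in Theorem \ref{thm:BH}, with $y_i^N=N\varrho(\lambda_i-E)$. We will derive the loop equations by rotating only the first matrix.

\subsection{The choice of a rotation}
Let $\delta:\A\to\A\otimes\A$ be the derivation with $\delta x_1=1\otimes x_1-x_1\otimes1$ and $\delta x_j=0$ for $j\neq1$. Then $\nabla_K:=\nabla_K^1$ acts on a polynomial $p$ by inserting $K$ into $\delta p$. We have $\delta\V\subset\A\otimes\V$ and $\delta\V^*\subset\V^*\otimes\A$. By \eqref{eq:aj},
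$$\delta P=\sum_{k,l}(a_1)_{kl}\big(u_k^*\otimes x_1u_l-u_k^*x_1\otimes u_l\big)=:\sum_ib_i\otimes c_i$$
with $b_i\in\V^*$ and $c_i\in\V$, and $(\delta P)^\dagger=-\delta P$. If $\beta=1$, the $b_i$ and $c_i$ have real coefficients.

\begin{lemma}\label{lem:Gamma}
There are $p,q^*\in\{u_l,x_1u_l:1\leq l\leq n\}$ such that
$$\Gamma:=\sum_i\varphi(b_ip)\,\varphi(qc_i)\neq0.$$
\end{lemma}

\begin{proof}
Consider on $\cH_\varphi$ the operator $T\zeta=\sum_{k,l}(a_1)_{kl}\langle\zeta,u_k\Omega\rangle u_l\Omega$. Then $\Gamma=\langle[x_1,T]p\Omega,q^*\Omega\rangle$. By Proposition \ref{prop:generic}, $T\neq0$, and its finite-dimensional range, which lies in $\K_1$, contains no eigenvector of $x_1$. Hence $[x_1,T]\neq0$. This operator is skew-adjoint and its range lies in the span of the $u_l\Omega$ and $x_1u_l\Omega$. So one of the stated matrix elements is non-zero.
\end{proof}

We fix such $p$ and $q$. If $\beta=1$, then $\varphi_N$, and hence $\varphi$, takes real values on the elements of $\cP$ with real coefficients. In that case $(\delta P)^\dagger=-\delta P$ gives
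\begin{equation}\label{eq:minus}
\sum_i\varphi(c_i^*p)\varphi(b_iq^*)=\sum_i\varphi(b_iq^*)\varphi(p^*c_i)=-\Gamma.
\end{equation}

We will apply \eqref{eq:ibp} to $B=pG(z)q$. We have
\begin{equation}\label{eq:dB}
\nabla_KB=-\sum_ipGb_i\,K\,c_iGq+(\nabla_Kp)Gq+pG(\nabla_Kq).
\end{equation}
So the sum of the products of traces in \eqref{eq:ibp} is of the form
$$\Psi_N(z)=-\sum_im_N^{b_ip}(z)\,m_N^{qc_i}(z)+\sum_l\tr(f_l)\,m_N^{p_l}(z),$$
with finitely many fixed $f_l\in\A$ and $p_l\in\cP$. Taking $\Phi=1$ and letting $N\to\infty$ for fixed $z\notin\R$, we find
\begin{equation}\label{eq:freeSD}
-\sum_im^{b_ip}(z)\,m^{qc_i}(z)+\sum_l\tau(f_l)\,m^{p_l}(z)=0.
\end{equation}

\subsection{From the mesoscopic to the microscopic scale}
Let $\cP_0\subset\cP$ be the finite set consisting of $1$ and of all $p_l$, $b_ip$, $qc_i$, $c_i^*p$, $b_iq^*$ and $p^*c_i$. Put $\eta_2=N^{-0.54}$ and
\begin{multline*}
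\cQ=\sum_{f\in\cP_0}\Big(\eta_2^4\,\|G(z_1)f^\circ G(z_1)\|_\HS^2+|m_N^f(z_1)-m^f(E)|^2\Big)\\
+|m_N(E+i\eta_2)-m(E)|^2+\sum_l|\tr f_l-\tau(f_l)|^2.
\end{multline*}
Since $N\eta_2^4/\eta_1^2=N^{-0.06}$, Proposition \ref{prop:two} and \eqref{eq:mp} give $\E\cQ\to0$. We put $\varepsilon_N=\max\{(\E\cQ)^{1/2},N^{-1/4}\}$.

Let $w_1,\dots,w_k$ lie in a fixed compact subset of $\C\setminus\R$, and write
$$\Sigma=1+\max_a|s_N(w_a)|,\qquad\hat G_a=\frac{G(z(w_a))}{N\varrho}.$$
The eigenvalues of $\hat G_a$ are $(y_i^N-w_a)^{-1}$. Hence
\begin{equation}\label{eq:Ghat}
\|\hat G_a\|\leq C,\qquad\|\hat G_a\|_\HS^2=\frac{\Im s_N(w_a)}{\Im w_a}\leq C\Sigma.
\end{equation}

\begin{lemma}\label{lem:transfer}
On the event $\cQ\leq\varepsilon_N$ we have, for $f,f'\in\cP_0$ and $A\in\{\hat G_a,\hat G_a^2\}$,
\begin{align}
m_N^f(z(w_1))&=m^f(E)+\varrho\,\varphi(f)\,(s_N(w_1)-i)+o(1)\Sigma,\label{eq:t1}\\
\Tr(f\hat G_1f'A)&=\varphi(f)\varphi(f')\Tr(\hat G_1A)+o(1)\Sigma.\label{eq:t2}
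\end{align}
Here $o(1)$ is bounded by a deterministic null sequence, uniformly in the $w_a$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $P$ for $[E-\eta_2,E+\eta_2]$. On our event,
\begin{gather}
\|\Pi f^\circ\Pi\|_\H\leq2\eta_2^2\|G(z_1)f^\circ G(z_1)\|_\HS=o(1),\label{eq:inside}\\
\frac1N\sum_{|\lambda_i-E|>\eta_2}\frac1{(\lambda_i-E)^2}\leq\frac{2\Im m_N(E+i\eta_2)}{\eta_2}\leq\frac C{\eta_2}.\label{eq:outside}
\end{gather}
With $z=z(w_1)$ we write
$$\tr(f^\circ G(z))-\tr(f^\circ G(z_1))=\tr\big(f^\circ G(z)\,(z-z_1)G(z_1)\big)$$
and insert $\Pi+(1-\Pi)$. Since $\|(z-z_1)G(z_1)\|\leq C$, the first part is at most $C\|\Pi f^\circ\Pi\|_\HS\|\hat G_1\|_\HS=o(1)\Sigma$. By \eqref{eq:outside} the second part is at most $C\eta_1/\eta_2=o(1)$. Moreover, $\tr(f^\circ G(z_1))=m^f(E)-\varphi(f)m(E)+o(1)$ on our event, and $m_N(z)-m(E)=\varrho(s_N(w_1)-i)$. This proves \eqref{eq:t1}.

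By \eqref{eq:outside} we also have $\|(1-\Pi)\hat G_a\|_\HS^2\leq C/(N\eta_2)=o(1)$. So, by \eqref{eq:Ghat}, we may replace $\hat G_1$ and $A$ on both sides of \eqref{eq:t2} by $\Pi\hat G_1\Pi$ and $\Pi A\Pi$, at a cost $o(1)\Sigma$. Now \eqref{eq:t2} follows from \eqref{eq:Ghat} and from $\|\Pi(f-\varphi(f))\Pi\|=o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\chi_0(t)=\exp(-t/(1-t))$ for $0\leq t<1$ and $\chi_0(t)=0$ for $t\geq1$. This function satisfies $|\chi_0'|\leq C_k\chi_0^{1-1/k}$ for each $k\geq1$. Put $\chi=\chi_0(\cQ/\varepsilon_N)$. We have $0\leq\chi\leq1$ and $\E\chi\to1$. So the probability measure with density $\chi/\E\chi$ differs from the original one by $o(1)$ in total variation, and it suffices to verify the hypothesis of Theorem \ref{thm:BH} under this measure.

We apply \eqref{eq:ibp} with
$$B=pG(z(w_1))q,\qquad\Phi=\chi\prod_{a=2}^ks_N(w_a),$$
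and we put $K=N^{-2}(B-\theta B^T)$. All terms vanish unless $\cQ\leq\varepsilon_N$. There are four kinds of terms.

\emph{The products of traces.} By \eqref{eq:t1},
$$\Psi_N(z(w_1))=\Psi(s_N(w_1))+o(1)\Sigma^2,$$
where $\Psi$ is a fixed quadratic polynomial with leading coefficient $-\Gamma\varrho^2$. By \eqref{eq:jump}, the main term of \eqref{eq:t1} becomes $m^f(E\pm i0)$ when $s_N(w_1)$ is replaced by $\pm i$. Hence the two boundary values of \eqref{eq:freeSD} at $E$ say that $\Psi(\pm i)=0$. Therefore
$$\Psi_N(z(w_1))=-\Gamma\varrho^2\big(s_N(w_1)^2+1\big)+o(1)\Sigma^2.$$

\emph{The transposed terms.} These occur only for $\beta=1$. Then $G^T=G$, and $f^T=f^*$ for polynomials $f$ with real coefficients. The last two terms of \eqref{eq:dB} contribute $O(N^{-1/2}\|\hat G_1\|_\HS)=o(1)\Sigma$. By \eqref{eq:t2} and \eqref{eq:minus}, the first one contributes
$$\theta\varrho^2\sum_i\Tr(c_i^*p\,\hat G_1\,b_iq^*\,\hat G_1)=-\theta\Gamma\varrho^2s_N'(w_1)+o(1)\Sigma.$$

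\emph{The derivatives of $s_N$.} Again by \eqref{eq:t2} and \eqref{eq:minus},
\begin{align*}
\nabla_Ks_N(w_a)&=-\varrho^2\sum_i\Big(\Tr(b_ip\,\hat G_1\,qc_i\,\hat G_a^2)-\theta\Tr(b_iq^*\,\hat G_1\,p^*c_i\,\hat G_a^2)\Big)\\
&=-(1+\theta)\Gamma\varrho^2\Tr(\hat G_1\hat G_a^2)+o(1)\Sigma.
\end{align*}
Here $1+\theta=2/\beta$, and
$$\Tr(\hat G_1\hat G_a^2)=\partial_{w_a}\frac{s_N(w_1)-s_N(w_a)}{w_1-w_a}.$$

\emph{The derivative of the cutoff.} We have $\|K\|\leq C/N$. For $f\in\cP_0$,
$$\|\nabla_K(G(z_1)f^\circ G(z_1))\|_\HS\leq\frac C{N\eta_1}\|G(z_1)f^\circ G(z_1)\|_\HS+\frac C{\sqrt N\eta_1^2}.$$
For $z=E+i\eta$ with $\eta\in\{\eta_1,\eta_2\}$,
$$|\nabla_Km_N^f(z)|\leq\frac CN\Big(1+\frac{\Im m_N(z)}\eta\Big).$$
Also $|\nabla_K\tr f_l|\leq C/N$. On $\{\cQ\leq\varepsilon_N\}$ these bounds give $|\nabla_K\cQ|\leq CN^{-0.45}$. Thus $|\nabla_K\chi|\leq o(1)\chi^{1-1/k}$. By Jensen's inequality, this term contributes at most
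$$o(1)\,\E\big[\chi^{1-1/k}\Sigma^{k-1}\big]\leq o(1)\big(1+\E[\chi\Sigma^k]\big).$$

We collect the four contributions and divide by $-\Gamma\varrho^2\,\E\chi$, which is possible by Lemma \ref{lem:Gamma}. The result is the hypothesis of Theorem \ref{thm:BH}. Hence $\sum_i\delta_{N\varrho(\lambda_i-E)}$ converges to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$. Since $\varrho=\pi\rho(E)$, this proves Theorem \ref{thm:main}. \qed

\section{Examples}\label{sect:examples}

\subsection{Commutator and anticommutator}
Let $P_1=i(x_1x_2-x_2x_1)$ and $P_2=x_1x_2+x_2x_1$. The atoms of their distributions are computed in \cite[Section 7]{ACSY}. We can now describe the rest of the spectrum.

\begin{corollary}
Suppose that the supports of $\mu_1$ and $\mu_2$ have at least five points each. Then Theorem \ref{thm:density} and the unitary case of Theorem \ref{thm:main} apply to $P_1$ and $P_2$, and the orthogonal case applies to $P_2$. Moreover:
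\begin{enumerate}
\item For the commutator, $\cS\subset\{0\}$.
\item For the anticommutator, each non-zero point of $\cS$ is of the form $2t_1t_2$, where $t_j$ is an atom of $\mu_j$.
\item If $\mu_1$ and $\mu_2$ have no atoms, then in both cases the density is continuous on $\R$, and the local statistics are universal at every point where it is positive.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $r_1=r_2=2$. The quadratic part of a product of two affine polynomials has a coefficient matrix of rank one, whereas here the rank is two. So $P_1-E$ and $P_2-E$ are irreducible for all $E$; in particular, $P_1$ and $P_2$ are not composite. For commuting scalars we have $P_1(t)=0$ and $P_2(t)=2t_1t_2$, which gives the statements on $\cS_2$.
\end{proof}

The anticommutator also shows that a condition on the supports is needed. Let $N$ be even, and let $A_1^N$ and $A_2^N$ be symmetries of trace zero. Then $\mu$ is the arcsine law on $[-2,2]$, and $P_2(X^N)$ commutes with $X_1^N$ and $X_2^N$. The irreducible representations of two symmetries have dimension one or two, and $P_2=\pm2$ in those of dimension one. So every eigenvalue in $(-2,2)$ has even multiplicity, and the local statistics are not given by a sine process. We do not claim that the bound $2r_j$ is optimal.

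\subsection{Multiplicative convolution}
For $P=x_1x_2x_1$ we have $r_1=2$ and $r_2=1$. If $E\neq0$, then $P-E$ is irreducible, since its commutative image $t_1^2t_2-E$ is irreducible and has the same degree. Hence $\cS_1=\{0\}$.

Let $A\geq0$ and $B$ be selfadjoint matrices with bounded norms, whose limiting distributions are supported on at least five and three points, respectively. Theorem \ref{thm:main} shows that $A^{1/2}UBU^*A^{1/2}$, with $U$ Haar unitary, has sine kernel statistics at all but finitely many energies in the bulk of the free multiplicative convolution. If neither distribution has an atom, the only possible exception is $E=0$.

\end{document}
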